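\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\LP}{\mathrm{LP}}
\newcommand{\AP}{\mathrm{AP}}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\src}{\mathrm{src}}
\newcommand{\out}{\mathrm{out}}
\newcommand{\ex}{\mathrm{ex}}
\newcommand{\cL}{\mathcal{L}}

\title{\bf One Extra Visit Suffices for the Asymmetric TSP}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
We prove that every feasible solution $x$ of the Held--Karp relaxation of the
asymmetric Traveling Salesman Problem supports a tour which visits each vertex
$v$ at most $\lceil x(\delta^-(v))\rceil+1$ times. The additive constant is
best possible. It follows that the integrality ratio is exactly $2$ on the
class of instances whose Held--Karp bound equals their assignment bound. This
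class contains all unweighted digraphs on $n$ vertices with Held--Karp bound
$n$, for which the best published ratio was $3+2\sqrt2\approx5.83$. For
arbitrary costs, we obtain twice the Held--Karp bound plus a term determined by
the laminar dual solution. The main tool is an exchange argument that finds an
arborescence with out-degrees in a given polymatroid. The proof does not give a
polynomial-time algorithm, and whether the ratio is $2$ on all instances remains
open.
\end{abstract}

\section{Introduction}

In the \textbf{Asymmetric Traveling Salesman Problem (ATSP)}, we look for a
cheapest closed walk through all vertices of a digraph. Its approximability is
far from understood. Karpinski, Lampis and Schmied~\cite{KLS} showed that it is
NP-hard to approximate within any factor below $75/74$. At that time no
constant ratio was known, and they singled out the distance between the lower
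and upper bounds as the main open problem. A constant was later achieved by
Svensson, Tarnawski and V\'egh~\cite{STV}, using the Held--Karp relaxation.
They asked whether the integrality ratio of this relaxation is $2$, which would
match the lower bound of Charikar, Goemans and Karloff~\cite{CGK}.

In this paper, we prove the bound $2$ in the basic case where the relaxation
has the same value as the assignment relaxation. Only the values are assumed to
agree: the fractional solution must still satisfy every cut constraint, and the
ratio can still be arbitrarily close to $2$. The bound comes from a rounding
theorem that holds for every fractional solution and controls the visits at all
vertices simultaneously. If the solution sends one unit through each vertex,
then its support contains a tour that visits no vertex three times.

We briefly review the earlier bounds. The constant of~\cite{STV} was lowered to
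$22+\epsilon$ by Traub and Vygen~\cite{TV22}, later to less than $15$ by
Vygen~\cite{V26}, and most recently to about $12.26$ by Hajiaghayi and
Yun~\cite{HY}. For unweighted digraphs, the first constant is due to
Svensson~\cite{S15} and the best published one is
$3+2\sqrt2+\epsilon$~\cite{V26}. K\"ohne, Traub and Vygen~\cite{KTV} showed
that the lower bound $2$ persists for unweighted digraphs.

Additive bounds of our kind are well known for undirected graphs. F\"urer and
Raghavachari~\cite{FR} and Singh and Lau~\cite{SL} find spanning trees that
exceed degree bounds by one. Hasanvand~\cite{Has} proved the conjecture of
Jackson and Wormald~\cite{JW} that every $1/(k-1)$-tough graph has a closed
spanning walk with at most $k$ visits per vertex. In digraphs, Bansal,
Khandekar and Nagarajan~\cite{BKN} find arborescences that exceed out-degree
bounds by two. Small degrees alone do not allow an arborescence to be completed
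to a tour, however. The completion imposes a condition on every vertex set.

\textbf{Overview:} As in Asadpour et al.~\cite{AGM}, our tour is a tree
together with a flow that balances it. The out-degree vectors for which a
suitable flow exists form a polymatroid. In Section~\ref{sec:arb}, we find an
arborescence inside this polymatroid. If a set $A$ has too many outgoing tree
edges, a counting argument shows that some subtree hanging from $A$ can be
reached along a path avoiding $A$. We insert this path one edge at a time. An
insertion may be blocked by another set, which we then relieve in the same way.

Progress is measured lexicographically, an idea taken from the alternating
trees of Haxell~\cite{Hax} and of Asadpour, Feige and Saberi~\cite{AFS}. The
form of the arborescence theorem was suggested by the topological theorems of
Aharoni and Berger~\cite{AB} and Kalai and Meshulam~\cite{KM}, but our proof
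uses no topology. Section~\ref{sec:visits} derives the bound on visits, and
Section~\ref{sec:atsp} applies it to costs.

\section{Preliminaries}

Throughout, $G=(V,E)$ is a strongly connected digraph without loops on
$n\ge2$ vertices. Parallel edges are allowed. We write $\delta^-(U)$ and
$\delta^+(U)$ for the edges entering and leaving $U\subseteq V$. A
\emph{tour} is a multiset of edges that is connected, spans $V$, and has equal
in-degree and out-degree at each vertex. This common degree is the number of
\emph{visits} to the vertex.

A \emph{Held--Karp point} is a vector $x\in\mathbb R_{\ge0}^E$ with
\[
x(\delta^-(v))=x(\delta^+(v))\quad(v\in V),\qquad
x(\delta^-(U))\ge1\quad(\emptyset\ne U\subsetneq V).
\]
We abbreviate $x(\delta^-(v))$ by $x(v)$. For costs $c\ge0$, let $\OPT$ be the
minimum cost of a tour and $\LP$ the minimum cost of a Held--Karp point. The
\emph{assignment bound} $\AP$ is the minimum obtained when the cut constraints
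are kept only for $|U|=1$. In a directed metric, it is the cost of a cheapest
cycle cover. Thus $\AP\le\LP\le\OPT$.

For $A\subseteq V$, let $\partial A$ be the set of vertices in $A$ that have
an in-neighbor outside $A$. A \emph{source} of a digraph is a strongly
connected component with no entering edge. We let $\src(A)$ denote the number
of sources of $G-A$. If $A\neq\emptyset$ and $x$ is a Held--Karp point, each of
these sources receives at least one unit of $x$, all of it from $A$. Hence
\begin{equation}\label{eq:src}
\src(A)\le x(\delta^+(A))=x(\delta^-(A))\le\sum_{v\in\partial A}x(v).
\end{equation}

Fix $r\in V$. Let $G'$ arise from $G$ by redirecting all edges that enter $r$
to a new vertex $r'$, which has no outgoing edges. By an \emph{arborescence}
we always mean a spanning out-arborescence of $G'$ with root $r$. One exists
because $G$ is strongly connected. Read as a subset of $E$, an arborescence $T$
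is connected and has exactly one edge entering each vertex of $V$. For
$A\subseteq V$, we write $\out_T(A)$ for the number of edges of $T$ with tail
in $A$, wherever their heads lie. The \emph{subtree} of $v$ consists of $v$ and
its descendants. All paths are simple, and $[\,\cdot\,]$ is $1$ if the enclosed
statement holds and $0$ otherwise.

\section{Constrained Arborescences}\label{sec:arb}

This section establishes our main tool.

\begin{theorem}\label{thm:arb}
Let $\rho:2^V\to\mathbb Z$ be submodular with $\rho(\emptyset)=0$, and suppose
that $\rho(A)\ge|A|+\src(A)$ for every nonempty $A\subseteq V$. Then there is
an arborescence $T$ with $\out_T(A)\le\rho(A)$ for all $A\subseteq V$.
\end{theorem}

\subsection{Replaceable Subtrees}

We begin with the counting argument.

\begin{lemma}\label{lem:count}
Let $T$ be an arborescence and $A\subseteq V$ a set with
$\out_T(A)>|A|+\src(A)$. Then there is a vertex $v$ whose parent lies in $A$
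and whose subtree $C$ avoids $A$, together with a path in $G'$ to $v$ that
starts outside $A\cup C$ and has all its other vertices in $C$.
\end{lemma}

\begin{proof}
Suppose not. We count the edges $(w,v)\in T$ with $w\in A$ in two groups.

If the subtree of $v$ meets $A$, choose in it a vertex $z\in A$ closest to
$v$. Then $z\ne r$, and $(w,v)$ is the last edge with tail in $A$ on the tree
path from $r$ to $z$. So $z$ determines the edge, and this group has at most
$|A|-[r\in A]$ members.

In the second group, the subtree $C$ of $v$ avoids $A$. These subtrees are
pairwise disjoint, since their top vertices have parents in $A$. Let $W$ be the
set of vertices that can reach $v$ inside $G'[C]$. No edge enters $W$ from
$C\setminus W$. By our supposition, none enters it from outside $A\cup C$
either. Thus all edges entering $W$ come from $A$.

If $v\ne r'$, then $W\subseteq V\setminus(A\cup\{r\})$, and so $W$ contains a
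source of $G-A$. If $v=r'$, then all in-neighbors of $r$ lie in $A$, and
$\{r\}$ is a further source unless $r\in A$. The second group therefore has at
most $\src(A)+[r\in A]$ members. Adding the two bounds contradicts the
hypothesis.
\end{proof}

\subsection{Exchanges}

For an arborescence $T$, put $\ex_T(A)=\out_T(A)-\rho(A)$. This function is
supermodular and integer valued. Let
\[
\mu=\min_T\ \max_{A\subseteq V}\ \ex_T(A).
\]
For the rest of this section we assume that $\mu\ge1$, and we work toward a
contradiction. An arborescence attaining the minimum is called \emph{optimal}.

Given an optimal $T$, a set $A$ is \emph{critical} if $\ex_T(A)=\mu$. Critical
sets are nonempty. By supermodularity, they are closed under union and
intersection. Let $M_0$ be the smallest critical set. A vertex $z\in V$ is
\emph{blocked} if it lies in a critical set, and \emph{free} otherwise. For a
blocked $z$, let $M(z)$ be the smallest critical set containing it.

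\begin{lemma}\label{lem:exchange}
Let $T$ be optimal and $u$ free. Suppose an arborescence $T'$ arises from $T$
by replacing an edge with tail $w$ by an edge with tail $u$. Then $T'$ is
optimal, and the following hold.
\begin{enumerate}
\item[(a)] We have $w\notin M_0$, and $M_0$ is unchanged.
\item[(b)] If $z$ is blocked and $w\notin M(z)$, then $z$ stays blocked and
$M(z)$ is unchanged.
\item[(c)] If $z$ is blocked and $w\in M(z)$, then $z$ becomes free.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $\ex_{T'}(X)=\ex_T(X)+[u\in X]-[w\in X]$. Every set containing $u$ has
$\ex_T\le\mu-1$, so $T'$ is optimal. Also, every critical set of $T$ that
avoids $w$ is critical for $T'$.

Let $X$ be critical for $T'$ and $Y$ critical for $T$. We claim that $X\cap Y$
is critical for $T$ and avoids $w$. If $u\notin X$, the displayed identity
forces $w\notin X$ and $\ex_T(X)=\mu$, and the claim follows. If $u\in X$, it
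forces $w\notin X$ and $\ex_T(X)=\mu-1$. In this case
$\ex_T(X\cup Y)\le\mu-1$, so supermodularity gives $\ex_T(X\cap Y)\ge\mu$. This
proves the claim.

Taking $Y=M_0$ shows that every such $X$ contains $M_0$ and that
$w\notin M_0$. This is (a). Taking $Y=M(z)$ shows that every such $X$ with
$z\in X$ contains $M(z)$, and that it can exist only if $w\notin M(z)$. This
gives (b) and (c).
\end{proof}

\subsection{Plans}

Lemma~\ref{lem:count} offers a whole path, while Lemma~\ref{lem:exchange}
inserts a single edge. We keep track of partly inserted paths as follows.

A \emph{plan} of length $m\ge0$ for an optimal $T$ is a sequence of pairs
$(Q_1,R_1),\dots,(Q_m,R_m)$. Here $Q_j$ is the path in $T$ from $r$ to a vertex
$u_j$, and $R_j$ is a path in $G'$, with at least one edge, from $u_j$ to a
vertex $v_j$. Whenever $u_1,\dots,u_j$ are blocked, we define the critical set
\[
A_j=M_0\cup M(u_1)\cup\dots\cup M(u_j);
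\]
in particular, $A_0=M_0$. A plan must satisfy three conditions.
\begin{enumerate}
\item[(P1)] The vertices $u_1,\dots,u_{m-1}$ are blocked.
\item[(P2)] For each $j$, the parent of $v_j$ in $T$ lies in $A_{j-1}$, and no
edge of $R_j$ has its tail in $A_{j-1}$.
\item[(P3)] For each $j$, no vertex of $R_j$ other than $u_j$ lies on any of
$Q_1,\dots,Q_j$.
\end{enumerate}
The \emph{signature} of the plan is $(|R_1|,\dots,|R_m|,\infty)$, where $|R_j|$
is the number of edges. By (P2), the vertices $u_j$ are distinct. Hence
$m\le n$, and there are finitely many signatures.

\begin{lemma}\label{lem:extend}
If $m=0$ or $u_m$ is blocked, then the plan can be extended by one more pair.
\end{lemma}

\begin{proof}
The set $A=A_m$ is critical, so $\out_T(A)=\rho(A)+\mu>|A|+\src(A)$. Take $v$,
$C$ and the path given by Lemma~\ref{lem:count}. Call this path $R_{m+1}$ and
its first vertex $u_{m+1}$. Conditions (P1) and (P2) hold.

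None of $u_1,\dots,u_{m+1}$ lies in $C$, because the first $m$ of them lie in
$A$. Since $C$ is closed under descendants, it contains none of their ancestors
either. So $C$ avoids $Q_1,\dots,Q_{m+1}$, which gives (P3).
\end{proof}

\begin{lemma}\label{lem:advance}
If $m\ge1$ and $u_m$ is free, then for some $i\le m$ there is an optimal
arborescence with a plan of signature
$(|R_1|,\dots,|R_{i-1}|,|R_i|-1,\infty)$.
\end{lemma}

\begin{proof}
We use induction on $m$. Let $e=(u_m,y)$ be the first edge of $R_m$, and let
$w$ be the parent of $y$. Form $T'$ by replacing the tree edge entering $y$ by
$e$; possibly $T'=T$. By (P3), $y$ lies on none of $Q_1,\dots,Q_m$. Thus $y$ is
not an ancestor of $u_m$, so $T'$ is an arborescence, and $T'$ still contains
all the paths $Q_j$. Lemma~\ref{lem:exchange} applies.

\noindent\textbf{Case ($w\notin A_{m-1}$):}
The vertices $u_1,\dots,u_{m-1}$ stay blocked, and $A_0,\dots,A_{m-1}$ are
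unchanged. Every $v_j$ has its parent in $A_{m-1}$, so $y$ is none of the
$v_j$. Their parents are therefore unchanged, and $e$ is not the last edge of
$R_m$. Moving $e$ from $R_m$ to $Q_m$ gives a plan for $T'$, as required with
$i=m$.

\noindent\textbf{Case ($w\in A_{m-1}$):}
As $w\notin M_0$, there is a least $\ell$ with $1\le\ell<m$ and
$w\in M(u_\ell)$. In $T'$, the vertices $u_1,\dots,u_{\ell-1}$ stay blocked, the
sets $A_0,\dots,A_{\ell-1}$ are unchanged, and $u_\ell$ is free. The parents of
$v_1,\dots,v_\ell$ lie in $A_{\ell-1}$, which avoids $w$, so they are unchanged
too. Hence the first $\ell$ pairs form a plan for $T'$, and the induction
hypothesis applies to it.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:arb}]
The empty sequence is a plan. Among all optimal arborescences and their plans,
choose one with lexicographically smallest signature. Either
Lemma~\ref{lem:extend} or Lemma~\ref{lem:advance} applies, and each produces a
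smaller signature. So the assumption $\mu\ge1$ is false.
\end{proof}

\section{Tours with Few Visits}\label{sec:visits}

We now complete the arborescence to a tour. The first statement is purely
combinatorial.

\begin{theorem}\label{thm:walk}
Let $k:V\to\{1,2,\dots\}$ satisfy
\[
\src(A)\le\sum_{v\in\partial A}(k(v)-1)
\qquad\text{for every nonempty }A\subseteq V.
\]
Then $G$ has a tour that visits each vertex $v$ at most $k(v)$ times.
\end{theorem}

\begin{proof}
Let $N[v]$ consist of $v$ and its in-neighbors. Define
\[
\rho(A)=\sum_{v\in A}k(v)-\sum_{v:\,N[v]\subseteq A}(k(v)-1)
       =|A|+\sum_{v\in\partial A}(k(v)-1).
\]
Each function $A\mapsto[\,N[v]\subseteq A\,]$ is supermodular, so $\rho$ is
submodular. Theorem~\ref{thm:arb} gives an arborescence $T$ with
$\out_T\le\rho$.

Consider the following transportation problem. Each vertex $u$ has supply
$k(u)-\out_T(\{u\})$, which is nonnegative because $\rho(\{u\})\le k(u)$. Each
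vertex $v$ has demand $k(v)-1$, which may be served from $N[v]$. Total supply
equals total demand, since $|T|=n$. For $Y\subseteq V$, the supply of
$A=\bigcup_{v\in Y}N[v]$ is at least
\[
\sum_{v\in A}k(v)-\rho(A)=\sum_{v:\,N[v]\subseteq A}(k(v)-1)
\ge\sum_{v\in Y}(k(v)-1).
\]
By Hall's theorem, there is an integral solution.

For each unit sent from $u$ to $v$, add to $T$ an edge $(u,v)$ of $G$ if
$u\neq v$, and a loop if $u=v$. Identify $r'$ with $r$. Every vertex $v$ now has
in-degree and out-degree exactly $k(v)$. Deleting the loops preserves balance,
and $T$ keeps the result connected.
\end{proof}

Our rounding theorem follows.

\begin{theorem}\label{thm:main}
The support of every Held--Karp point $x$ contains a tour that visits each
vertex $v$ at most $\lceil x(v)\rceil+1$ times.
\end{theorem}

\begin{proof}
Apply Theorem~\ref{thm:walk} to the support of $x$, with
$k(v)=\lceil x(v)\rceil+1$. Its hypothesis holds by~\eqref{eq:src}.
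\end{proof}

The extra visit is necessary. Direct each edge of the Petersen graph both ways
and put $x_e=1/3$ everywhere. This is a Held--Karp point with $x(v)=1$ for all
$v$, but there is no Hamiltonian cycle.

Theorem~\ref{thm:walk} also extends the Jackson--Wormald statement, proved
in~\cite{Has}, to digraphs. Indeed, in an undirected graph every component of
$G-A$ is a component of $G-\partial A$. So for a constant $k\ge2$, the
hypothesis holds in every connected $1/(k-1)$-tough graph.

\section{ATSP}\label{sec:atsp}

We prove two statements about costs. The first determines an integrality ratio
exactly.

\begin{theorem}\label{thm:two}
Every instance with $\LP=\AP$ satisfies $\OPT\le2\,\LP$. The factor $2$ is best
possible for this class.
\end{theorem}

The second applies to all instances. It uses the following normal form, due to
Svensson, Tarnawski and V\'egh~\cite{STV} and strengthened by Traub and
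Vygen~\cite[Section~3]{TV22}. Every instance has an optimal Held--Karp point
$x$, a laminar family $\cL$ and weights $y_S>0$ for $S\in\cL$, with these
properties after $G$ is restricted to the support of $x$:
\begin{itemize}
\item For each $S\in\cL$, the graph $G[S]$ is strongly connected and
$x(\delta^-(S))=1$.
\item We have $\LP=\sum_S y_S$, and every tour $F$ costs
$\sum_S y_S\,|F\cap\delta^-(S)|$.
\item Any two vertices of $S\in\cL$ are joined, in either direction, by a path
in $G[S]$ that leaves each member of $\cL$ at most once.
\end{itemize}
Let the \emph{entry cost} of a walk be the total weight of the sets it enters,
counted with multiplicity. Define its \emph{exit cost} likewise. An
\emph{entry vertex} of $S$ is the head of an edge in $\delta^-(S)$. Let
$\Delta_S$ be the maximum, over entry vertices $a,b$ of $S$, of the least exit
cost of an $a$--$b$ path in $G[S]$.

\begin{theorem}\label{thm:general}
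Every instance satisfies $\OPT\le2\,\LP+2\sum_{S\in\cL}\Delta_S$. In
particular, $\OPT\le2h\,\LP$ if every vertex lies in at most $h$ members of
$\cL$.
\end{theorem}

Note that $\Delta_S=0$ whenever $S$ has a single entry vertex.

\subsection{Construction}

For Theorem~\ref{thm:general}, we turn the sets of $\cL$ into vertices.
Introduce a \emph{gate} $g_S$ for each $S\in\cL$. If an edge $e=(u,v)$ enters
exactly the sets $S_1\supset\dots\supset S_j$, where $j\ge0$, replace it by a
path of new edges
\[
u\to g_{S_1}\to\dots\to g_{S_j}\to v
\]
carrying flow $x_e$. Call the resulting graph $\hat G$ and the resulting
circulation $\hat x$. Exactly one unit passes through each gate.

The vector $\hat x$ is a Held--Karp point. A cut that separates two original
vertices is crossed at least as much as in $G$. Any other cut has only gates on
one side, and the unit of flow through one of these gates starts and ends on
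the other side. By Theorem~\ref{thm:main}, $\hat G$ has a tour that visits each
gate at most twice.

\subsection{Tour from Gates}

\begin{lemma}\label{lem:lift}
Let $u\to g_{S_1}\to\dots\to g_{S_j}\to v$ be a path in $\hat G$ with
$u,v\in V$. Then $G$ has a walk from $u$ to $v$ of entry cost at most
$\sum_{i=1}^j(y_{S_i}+\Delta_{S_i})$.
\end{lemma}

\begin{proof}
For $j=0$, the path is an edge of $G$ that enters no set. Let $j\ge1$. The
edges of the path stem from edges $e_0,\dots,e_j$ of $G$, with heads
$a_0,\dots,a_j=v$. Both $a_{i-1}$ and $a_i$ are entry vertices of $S_i$. Take
$e_0$, followed for each $i$ by an $a_{i-1}$--$a_i$ path of exit cost at most
$\Delta_{S_i}$.

Put $H(z)=\sum_{S\ni z}y_S$. For any walk from $u$ to $v$, the entry cost equals
the exit cost plus $H(v)-H(u)$. Let $H_1$ be the total weight of the sets
strictly containing $S_1$. These are exactly the sets containing both ends of
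$e_0$, so $e_0$ has exit cost $H(u)-H_1$. By construction, each $S_{i+1}$ is a
maximal member of $\cL$ strictly inside $S_i$, and $S_j$ is the smallest member
containing $v$. Hence $H(v)=H_1+\sum_i y_{S_i}$. Adding these terms gives the
bound.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
Write the tour of $\hat G$ as a closed walk and cut it at the original vertices.
Replace each piece using Lemma~\ref{lem:lift}. We obtain a tour of $G$ of cost
at most $2\sum_S(y_S+\Delta_S)$. The third property of the normal form gives
$\Delta_S\le\sum_{S'\subsetneq S}y_{S'}$, and therefore
$\sum_S\Delta_S\le(h-1)\LP$.
\end{proof}

\subsection{Tight Instances}

The following ladders are a variant of the examples in~\cite{CGK,KTV}. We
include the argument in order to check that they have $\LP=\AP$.

Fix an integer $q\ge2$. The gadget $H_k$ has an entering and a leaving edge on
its left side, and likewise on its right side. The gadget $H_0$ is a single
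vertex of weight $0$. For $k\ge1$, the gadget $H_k$ is a row
\[
v_0,\ B_1,\ v_1,\ \dots,\ B_q,\ v_q .
\]
Each $v_i$ is a vertex of weight $q^k$, and each $B_i$ is a copy of $H_{k-1}$.
Neighbors in the row are joined by a \emph{link}, made of one rightward and one
leftward edge. Each $B_i$ is turned sideways: the two rightward edges at $B_i$
serve as its left pair, and the two leftward edges as its right pair. The left
and right pairs of $H_k$ itself are at $v_0$ and $v_q$.

Let $G_k$ be obtained by joining $v_q$ to $v_0$ with one more link. The cost of
an edge is the weight of its head. The total weight is $W=k(q+1)q^k$.

\begin{lemma}\label{lem:tight}
For $k\ge1$, the instance $G_k$ has $\LP=\AP=W$ and
$\OPT\ge2k(q-1)q^k-q^{k+1}$.
\end{lemma}

\begin{proof}
Every vertex has in-degree and out-degree $2$. The underlying multigraph arises
from a doubled cycle by repeatedly expanding a vertex into a doubled path, with
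two of the old edges at each end. This preserves $4$-edge-connectivity. Indeed,
all cuts are even, and a new cut of size $2$ would consist of one link of the
path. Removing the path from one side would then leave a cut of size $2$ in the
old graph. So $x_e=1/2$ is a Held--Karp point of cost $W$. Clearly $\AP\ge W$.

Fix a tour. The \emph{net flow} $d$ of a gadget is the multiplicity of its left
entering edge minus that of its left leaving edge. Put $F_k=2k(q-1)q^k$. We show
by induction that the visits to a copy of $H_k$ cost at least $F_k$ if $d=0$,
and at least $F_k-q^{k+1}$ in any case. This is trivial for $k=0$.

On each link of the row, the rightward multiplicity exceeds the leftward one by
$d$. Let $a_i$ and $a_i'$ be the smaller multiplicities on the two links at
$B_i$. Then $B_i$ has net flow $a_i-a_i'$, and the edges from $B_i$ to $v_{i-1}$
and $v_i$ are used $a_i+a_i'+|d|$ times in total. By induction, these edges and
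the visits to $B_i$ cost at least
\[
F_{k-1}+q^k\bigl(a_i+a_i'+|d|-[a_i\ne a_i']\bigr)
\ \ge\ F_{k-1}+q^k\bigl(2\min(a_i,a_i')+|d|\bigr).
\]
If $d=0$, connectivity allows at most one unused link in the row. Summing over
$i$ gives at least $qF_{k-1}+2(q-1)q^k=F_k$. If $d\ne0$, the sum is at least
$qF_{k-1}+q^{k+1}\ge F_k-q^{k+1}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:two}]
By duality, there are weights $w_v\ge0$ and potentials $p_v$ with
$\sum_v w_v=\AP$ and $c(u,v)\ge w_v+p_v-p_u$ on every edge. Let $x$ be an optimal
Held--Karp point. Since $\LP=\AP$, it is also optimal for the assignment
relaxation. By complementary slackness, $c(u,v)=w_v+p_v-p_u$ on its support, and
$x(v)=1$ whenever $w_v>0$.

The tour from Theorem~\ref{thm:main} thus visits each vertex of positive weight
at most twice. The potentials cancel along it, so it costs at most
$2\sum_v w_v=2\,\LP$. Lemma~\ref{lem:tight}, with $k,q\to\infty$, shows that the
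factor cannot be lowered.
\end{proof}

Theorem~\ref{thm:two} also limits hardness reductions. Comparing $\LP$ with
$\AP$ distinguishes, in polynomial time, instances with $\OPT=\AP$ from those
with $\OPT>2\,\AP$. Unless $\mathrm P=\mathrm{NP}$, a reduction whose
yes-instances attain the assignment bound therefore cannot prove an
inapproximability factor above $2$. This covers every reduction whose
yes-instances are Hamiltonian unweighted digraphs.

\section{Concluding Remarks}

We have shown that one extra visit per vertex suffices to round any Held--Karp
point, and that the integrality ratio is exactly $2$ when $\LP=\AP$.

This falls short of the conjectured ratio $2$ for all instances. The term
$\sum_S\Delta_S$ in Theorem~\ref{thm:general} can be large when the dual sets
are deeply nested. Even when the cost of an edge depends only on its head,
Theorem~\ref{thm:main} yields the factor $2$ only if no vertex of positive
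weight has $1<x(v)<3/2$. A version of Theorem~\ref{thm:arb} that also controls
the cost of the balancing flow would close this second gap.

Finally, the exchange procedure is finite, but the number of signatures is
exponential. It would be interesting to find the tour of
Theorem~\ref{thm:main} in polynomial time.

\end{document}
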